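\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[left=1.2in,top=.9in,right=1.2in,bottom=.9in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\XX}{\mathscr X}
\newcommand{\OO}{\mathscr O}
\newcommand{\JJ}{\mathscr J}
\newcommand{\II}{\mathscr I}
\newcommand{\WW}{\mathscr W}
\newcommand{\NN}{\mathscr N}
\newcommand{\EE}{\mathscr E}
\newcommand{\CC}{\mathscr C}
\newcommand{\GG}{\mathscr G}
\newcommand{\VV}{\mathscr V}
\newcommand{\PP}{\mathbb P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ch}{char}
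\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[$u$-invariant and a local-global principle]
{On the $u$-invariant of function fields of arbitrary dimension
over complete local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a function field in $n$ variables over a complete discretely
valued field $K$ of characteristic not $2$, with residue field $\kappa$. We
prove that a quadratic form over $F$ is isotropic if its Witt index is at least
$2^{n+1}+2n(n+1)$ over every rank one completion of $F$. If $\ch(K)=0$ and
$\ch(\kappa)=2$, we deduce that $u(F)\le 2^{n+2}([\kappa:\kappa^2]+n+8)$. If
$\ch(\kappa)\ne2$, we bound $u(F)$ by the $u$-invariants of function fields
over $\kappa$. We also obtain period-index bounds, including at the residue
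characteristic. The results hold over complete local domains of any dimension.
\end{abstract}

\maketitle

Let $F$ be a function field in $n$ variables over a complete discretely valued
field $K$, and let $\kappa$ be the residue field of $K$. One would like to
bound $u(F)$, the supremum of the dimensions of anisotropic quadratic forms
over $F$, in terms of $\kappa$. For $n=1$ this can be done by patching. The
case $\ch(\kappa)\neq2$ is due to Harbater, Hartmann and Krashen (\cite{hhk};
see \cite{mehmeti}, \cite{bdm} for more general valuations). For $\ch(K)=0$
and $\ch(\kappa)=2$, Parimala and Suresh (\cite{ps2}) proved that $u(F)$ is
finite when $[\kappa:\kappa^2]$ is finite.

These patching arguments are confined to curves. For $n\ge2$, the published
bounds known to us come from systems of quadratic forms, by the method of Tsen
and Lang. They apply when $K$ is a $C_i$-field and, by work of Heath-Brown and
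Leep (\cite{hb}, \cite{leep}), when $K$ is a $p$-adic field. In this article we
treat arbitrary $n$ and arbitrary residue fields. Let $u^{(n)}(k)$ denote the
supremum of $u(E)$ over the function fields $E$ in $n$ variables over a field
$k$. We prove the following (\ref{theorem:u}, \ref{cor:dvr}).

\begin{theoremintro}
Let $K$ be a complete discretely valued field with residue field $\kappa$, and
let $n\ge0$.
\begin{enumerate}
\item[(i)] If $\ch(K)=0$ and $\ch(\kappa)=2$, then
$$u^{(n)}(K)\le 2^{n+2}[\kappa:\kappa^2]+2^{n+2}(n+8).$$
\item[(ii)] If $\ch(\kappa)\ne2$, then
$$2u^{(n)}(\kappa)\le u^{(n)}(K)\le 2u^{(n)}(\kappa)+2^{n+2}(n+8).$$
\end{enumerate}
\end{theoremintro}

The coefficient of $[\kappa:\kappa^2]$ in (i) cannot be lowered
(\ref{remark:lower}). For $n=1$ it is the coefficient conjectured in
(\cite{ps1}). Our method does not remove the term $2^{n+2}(n+8)$, which is
independent of the fields.

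Theorem 1 rests on a local-global principle valid in all dimensions, which is
our main result (\ref{theorem:lgp}).

\begin{theoremintro}
Let $R$ be a henselian noetherian local domain which is not a field, and let
$K$ be its field of fractions. Let $F$ be an extension of $K$ of finite
transcendence degree with $\ch(F)\ne2$, and put $n=\dim(R)+\trdeg(F/K)-1$. Let
$q$ be a nondegenerate quadratic form over $F$. Suppose that for every rank one
valuation $v$ of $F$ which is non-negative on $R$, the Witt index of $q$ over
the completion $F_v$ is at least $2^{n+1}+2n(n+1)$. Then $q$ is isotropic over
$F$.
\end{theoremintro}

For curves over complete discretely valued fields, local isotropy suffices as
soon as $\dim(q)\ge3$ (\cite{hhk}, \cite{ctps}, \cite{mehmeti}). In general
the bound on the Witt index has to grow exponentially: an example based on a
theorem of Auel and Suresh shows that it must exceed $2^{n-1}$
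(\ref{remark:sharp}).

The upper bounds of Theorem 1 hold over every complete local domain $R$ of
positive dimension, with $n$ as in Theorem 2. Thus they apply to finite
extensions of $\kappa((x_1,\dots,x_m))$ for all $m$ when $\ch(\kappa)\neq2$.
For $m=2$, see (\cite{hhk2}, \cite{hu}). In higher dimension Benoist
(\cite{benoist}) has bounded the level and the Pythagoras number of such
fields. We also prove a version of Theorem 2 for diagonal forms of prime
degree. With a result of Matzri, it shows that if $\ch(K)=0$, $\ch(\kappa)=p$
and $[\kappa:\kappa^p]$ is finite, then every function field over $K$ has
finite Brauer $p$-dimension (\ref{theorem:brauer}). For curves this is proved
in (\cite{ps1}). For $p$-adic surfaces and periods prime to $p$, period-index
bounds are given in (\cite{aaikl}).

The proof of Theorem 2 does not use resolution of singularities. By compactness
of the Riemann-Zariski space and an induction on dimension, we find $n+1$
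subspaces defined over $F$ such that, at each valuation, one of them is close
to being totally isotropic. The large Witt index leaves room to make these
subspaces orthogonal, and then to combine them linearly into one subspace which
is close to being totally isotropic everywhere. Following Tsen and Lang, we
then regard $q=0$ as a system of equations over $R$ for sections of a line
bundle on a projective model. As in (\cite{hb}), the point is to find a
nonsingular zero of the reduction of this system. We obtain one from our
subspace, and Hensel's lemma finishes the proof.

\section{Valuations, models and general position}

In this section we fix notation and prove the geometric lemmas used later.

Throughout the paper $R$ is a henselian noetherian local domain which is not a
field, with maximal ideal $\mm$, residue field $\kappa$ and field of fractions
$K$. Let $F$ be an extension of $K$ of finite transcendence degree. We do not
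assume that $F/K$ is finitely generated. We call
$$n=\dim(R)+\trdeg(F/K)-1$$
the {\it relative dimension} of $F$ over $R$.

All valuations $w$ of $F$ are assumed to be non-negative on $R$. We write
$\OO_w$, $\kappa(w)$ and $\Gamma_w$ for the valuation ring, the residue field
and the value group, and $r(w)$ for the rational rank of $\Gamma_w$. If $\pp$
is the center of $w$ in $R$, then Abhyankar's inequalities for $R_\pp$ and for
the extension $F/K$ (\cite{abhyankar}) give
\begin{equation}\label{eq:abhyankar}
r(w)+\trdeg(\kappa(w)/\kappa(\pp))+\dim(R/\pp)\le n+1 .
\end{equation}
Let $\Omega$ be the set of valuations of rank one, and let $F_v$ be the
completion of $F$ at $v\in\Omega$. Let $\VV$ be the set of valuations, of any
rank, which are centered at $\mm$. By \eqref{eq:abhyankar}, each $w\in\VV$ has
finite rank, and hence has a coarsening in $\Omega$. The set $\VV$ is closed in
the Riemann-Zariski space of $F$ over $R$, so it is quasi-compact
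(\cite[VI, \S17]{zs}).

By a {\it model} we mean an integral projective $R$-scheme $\XX$ dominating
$\Spec(R)$, with a $K$-embedding of its function field into $F$ over which $F$
is algebraic. We denote the special fiber by $X$. If $P\in\XX$ lies over
$\pp$, the dimension inequality (\cite[15.5]{matsumura}) gives
\begin{equation}\label{eq:dimension}
\dim(\OO_{\XX,P})+\trdeg(\kappa(P)/\kappa(\pp))+\dim(R/\pp)\le n+1 .
\end{equation}
Hence $\dim(\XX)\le n+1$ and $\dim(X)\le n$. Every non-empty closed subset of
$\XX$ meets $X$. Every valuation has a center on $\XX$, and the center map
$\VV\to X$ is continuous and surjective. For a coherent fractional ideal $\II$
on $\XX$, let $w(\II)$ be the least value of $w$ on the stalk of $\II$ at the
center of $w$. When we pass to a model dominating $\XX$, we replace $\II$ by
the fractional ideal it generates. This does not change $w(\II)$.

Finitely many $F$-points of projective $R$-schemes extend to morphisms on some
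model dominating $\XX$, namely on the closure of the image of $\Spec(F)$ in the
product of $\XX$ with these schemes. In particular any two models are dominated
by a third. Using Grassmannians and blow-ups we see that, on all sufficiently
large models, a given subspace of $F^N$ comes from a subbundle of $\OO^N$, and
a given non-zero coherent fractional ideal is invertible.

\begin{lemma}\label{lemma:general}
Suppose that $\kappa$ is infinite. Let $\psi:\mathscr A\to\OO^N$ be a map of
vector bundles on a model $\XX$, and $\mathscr L$ a line bundle such that
$\mathscr A\otimes\mathscr L$ is generated by global sections. Let $U$ be an
open subset of $X$ at each point of which $\psi$ has rank at least $c+n$. Then
there are $c$ global sections of $\mathscr A\otimes\mathscr L$ whose images
under $\psi$ are linearly independent at each point of $U$.
\end{lemma}

\begin{proof}
Choose $e$ sections which generate $\mathscr A\otimes\mathscr L$. On $X$, the
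$c$-tuples of linear combinations of these sections are parametrized by
$\mathbb A^{ec}_\kappa$. At a point of $U$ where $\psi$ has rank $\rho$, the
tuples with dependent images form a closed set of codimension
$\rho-c+1\ge n+1$. Since $\dim(U)\le n$, the tuples which fail at some point of
$U$ lie in a proper closed subset of $\mathbb A^{ec}_\kappa$. Choose a
$\kappa$-point outside it and lift its coordinates to $R$.
\end{proof}

\begin{lemma}\label{lemma:pencils}
Suppose that $\kappa$ is infinite. Then every model is dominated by a model
which has a finite $R$-morphism to $(\PP^1_R)^n$.
\end{lemma}

\begin{proof}
For $0\le j\le n$ we construct a model $\XX$, dominating the given one, with a
morphism to $(\PP^1_R)^j$ such that the fibers of $X\to(\PP^1_\kappa)^j$ have
dimension at most $n-j$. For $j=0$ the given model will do.

Suppose that this has been done for some $j<n$. Embed $\XX$ in a projective
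space of positive dimension over $R$, and let $\mathbf P$ be the projective
space of forms of degree $j+1$ over $\kappa$. Any $j+2$ distinct points impose
independent conditions on these forms. Hence, for each geometric point $s$ of
$(\PP^1_\kappa)^j$, the forms which vanish on some component of $X_s$ of
dimension $n-j$ make up a set of codimension at least $j+2$. As $s$ varies,
these forms lie in a closed subset of $\mathbf P$ of codimension at least $2$.
Since $\kappa$ is infinite, there is a line in $\mathbf P$ which misses this
subset and is spanned by forms $\bar g,\bar h$ over $\kappa$, with $\bar g$ not
identically zero on $X$. Lift them to forms $g,h$ over $R$, and let
$\XX'\subset\XX\times\PP^1_R$ be the closure of the graph of $(g:h)$. Each
geometric fiber of $X'\to(\PP^1_\kappa)^{j+1}$ is contained in the intersection
of some $X_s$ with a member of the pencil. So it has dimension at most $n-j-1$.

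For $j=n$, the closed set where $\XX\to(\PP^1_R)^n$ is not quasi-finite does
not meet $X$, and so is empty. The morphism is proper, hence finite.
\end{proof}

The next lemma is an iteration of Castelnuovo's base point free pencil trick.
The number $\ell^n$ occurs for a similar reason in (\cite{fos}).

\begin{lemma}\label{lemma:multiplication}
Let $\XX\to(\PP^1_R)^n$ be a finite morphism, $\OO(1)$ the pull-back of
$\OO(1,\dots,1)$ and $\NN$ a line bundle on $\XX$. Let $\ell\ge2$. There is an
integer $e_0$ with the following property. For every $e\ge e_0$ and every
positive multiple $s$ of $\ell-1$, there are $\ell^n$ sections
$z_\alpha\in H^0(\XX,\OO(s))$ such that
$$H^0(\XX,\NN(e+\ell s))=\sum_\alpha z_\alpha^{\ell-1}H^0(\XX,\NN(e+s)).$$
\end{lemma}

\begin{proof}
For $\mathbf b\in\mathbb Z^n$, let $\NN(\mathbf b)$ be the twist of $\NN$ by
the pull-back of $\OO(\mathbf b)$. There is an $e_0$ such that
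$H^1(\XX,\NN(\mathbf b))=0$ whenever all $b_i\ge e_0$. Indeed, the
corresponding vanishing holds for all higher cohomology groups of any coherent
sheaf on $(\PP^1_R)^n$. This follows by descending induction on the degree,
writing the sheaf as a quotient of a sum of line bundles.

Let $g_j,h_j$ be the homogeneous coordinates on the $j^{\rm th}$ factor, and
$\mathbf e_j$ the $j^{\rm th}$ basis vector of $\mathbb Z^n$. The sections
$g_j^s,h_j^s$ have no common zero, so they give an exact sequence
$$0\to\NN(\mathbf b-s\mathbf e_j)\to\NN(\mathbf b)^{\oplus 2}
\to\NN(\mathbf b+s\mathbf e_j)\to0 .$$
If all $b_i\ge e_0+s$, it follows that
$$H^0(\NN(\mathbf b+s\mathbf e_j))
=g_j^sH^0(\NN(\mathbf b))+h_j^sH^0(\NN(\mathbf b)).$$
Start with $\mathbf b=(e+s,\dots,e+s)$ and apply this $\ell-1$ times for each
$j$. We find that $H^0(\NN(e+\ell s))$ is the sum of the products of
$H^0(\NN(e+s))$ with the $\ell^n$ monomials
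$$\prod_{j=1}^n g_j^{s\alpha_j}h_j^{s(\ell-1-\alpha_j)},
\qquad 0\le\alpha_j\le\ell-1.$$
Since $\ell-1$ divides $s$, each of these monomials is the $(\ell-1)^{\rm th}$
power of a section of $\OO(s)$.
\end{proof}

\begin{lemma}\label{lemma:infinite}
Suppose that $\kappa$ is finite, and let $\ell$ be a prime. There is an
extension $F'/F$, which is a union of finite extensions of degree prime to
$\ell$, and a henselian noetherian local ring $R'\subset F'$, integral over
$R$, with infinite residue field. The relative dimension of $F'$ over $R'$ is
$n$.
\end{lemma}

\begin{proof}
Choose a prime $\ell'\ne\ell$. Let $R_j$ be the finite \'etale local
$R$-algebra of degree $(\ell')^j$. It is Galois over $R$. The limit of the
$R_j$ is a henselian local ring with infinite residue field, and it is
noetherian (\cite[$0_{\rm III}$, 10.3.1.3]{ega}). Let $R'$ be its image under
an $R$-homomorphism to an algebraic closure of $F$, and let $F'=F(R')$.
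\end{proof}

\section{Local-global principle - approximation}

Let $\ell$ be a prime not equal to $\ch(F)$, and let
$$f=a_1X_1^\ell+\dots+a_NX_N^\ell,\qquad a_i\in F^*.$$
In this section we use subspaces on which $f$ vanishes over the fields $F_v$ to
construct a subspace of $F^N$ on which $f$ is small at every $w\in\VV$.

Fix a non-zero element $\pi\in\mm$. Choose a model on which the fractional
ideal generated by $\pi^{-1}$, the $a_i$ and the $(\ell a_i)^{-1}$ is
invertible, and let $\JJ$ be its inverse. In this section and the next, all
models dominate this one. We have
\begin{equation}\label{eq:J}
\JJ\subset\pi\OO,\qquad a_i\JJ\subset\OO,\qquad \JJ\subset\ell a_i\OO .
\end{equation}
In particular $w(\JJ)>0$ for $w\in\VV$.

Let $W$ be a non-zero subspace of $F^N$ and $w$ a valuation. Then
$W\cap\OO_w^N$ is a free direct summand of $\OO_w^N$. Write the restriction of
$f$ in a basis of this module, and let $w(f|W)\in\Gamma_w\cup\{\infty\}$ be the
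least value of a coefficient. This does not depend on the basis. We say that
$W$ is {\it good} at $w$ if
$$w(f|W)\ge4w(\JJ).$$
If $W$ is good at $w$, so are its non-zero subspaces. If $W$ comes from a
subbundle $\WW$ of $\OO^N$ on a model, the coefficients of $f$ in local bases
of $\WW$ generate a fractional ideal $f(\WW)$, and $w(f|W)=w(f(\WW))$.

\begin{lemma}\label{lemma:conductor}
Let $W$ be a non-zero subspace of $F^N$ and $e\geq 1$. On every sufficiently
large model there is an invertible ideal $\CC\subset\OO$ such that
$\CC f(\WW)\subset\JJ^e$, and such that $w(\CC)=0$ if and only if
$w(f|W)\ge ew(\JJ)$.
\end{lemma}

\begin{proof}
Make $\OO+\JJ^{-e}f(\WW)$ invertible and let $\CC$ be its inverse.
\end{proof}

A {\it coordinate subspace} of $F^N$ is the span of some of the standard basis
vectors. We say that a coordinate subspace $V$ has {\it local index at least
$m$} if, for every $v\in\Omega$, the form $f$ vanishes on some subspace of
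$V\otimes F_v$ of dimension $m$.

\begin{lemma}\label{lemma:zariski}
Let $V$ be a coordinate subspace of local index at least $m\ge1$. Then every
sufficiently large model $\XX$ has the following property. For each $P\in\XX$
there is a subbundle $\WW$ of $\OO^N$ of rank $m$, contained in $V$, with
$f(\WW)_P\subset\JJ_P^5$.
\end{lemma}

\begin{proof}
Let $w\in\VV$ and let $v\in\Omega$ be its rank one coarsening. Choose a
subspace of $V\otimes F_v$ of dimension $m$ on which $f$ vanishes, and a basis
of it consisting of integral vectors with independent reductions. Approximating
these vectors by vectors of $V$, we get a subspace $W\subset V$ of dimension
$m$ with $v(f|W)>5v(\JJ)$. A basis of $W\cap\OO_w^N$ is also a basis of
$W\cap\OO_v^N$. Hence $w(f|W)>5w(\JJ)$.

For fixed $W$, the inequality $w(f|W)\ge5w(\JJ)$ defines an open subset of
$\VV$ by (\ref{lemma:conductor}). Since $\VV$ is quasi-compact, finitely many
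of these open sets cover it. Take a model on which (\ref{lemma:conductor}),
with $e=5$, holds for the corresponding subspaces. The open sets on which the
ideals $\CC$ are trivial cover $X$. Therefore they cover $\XX$.
\end{proof}

We have no control on the number of subspaces in this covering. At a small cost
in precision, the next proposition reduces it to $n+1$.

\begin{prop}\label{prop:cover}
Let $V_0,\dots,V_n$ be coordinate subspaces, not necessarily distinct, of local
index at least $m\ge1$. Then there are subspaces $W_k\subset V_k$ of dimension
$m$, $0\le k\le n$, such that at every $w\in\VV$ at least one $W_k$ is good.
\end{prop}

\begin{proof}
Choose a model $\XX$ on which (\ref{lemma:zariski}) holds for all the $V_k$. We
construct the $W_k$ together with coherent ideals
$\JJ=\II_0\subset\II_1\subset\dots\subset\II_{n+1}$ such that
\begin{enumerate}
\item[(a)] the closed set $Z_k$ defined by $\II_k$ has dimension at most $n-k$;
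\item[(b)] $W_k$ is good at every $w\in\VV$ for which
$$(\ell+1)w(\II_k)\ge w(\JJ)>(\ell+1)w(\II_{k+1}).$$
\end{enumerate}
This will prove the proposition. Indeed, $Z_{n+1}$ is empty, so for every
$w\in\VV$ we have $(\ell+1)w(\II_0)\ge w(\JJ)>0=w(\II_{n+1})$. Hence the
inequalities in (b) hold for some $k$.

Since $\JJ\ne0$, (a) holds for $k=0$. Suppose that $\II_k$ has been
constructed. If $Z_k$ is empty, let $\II_{k+1}=\OO$ and choose $W_k$
arbitrarily. Otherwise let $S$ be the set of generic points of $Z_k$. Since
$\XX$ is projective, $S$ lies in an affine open set. Let $A$ be the semi-local
ring at $S$. For $P\in S$, let $\xi_P$ be an $N\times m$ matrix over $A_P$
whose columns are a basis at $P$ of a subbundle given by (\ref{lemma:zariski})
for $V_k$. Put $M=6(\ell+1)$. The ring $A/\II_k^MA$ is artinian, and is the
product of the rings $A_P/\II_k^MA_P$. So there is a matrix $\xi$ over $A$,
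with columns in $V_k$, such that
$$\xi\equiv\xi_P \pmod{\II_k^MA_P}\qquad\text{for all }P\in S.$$
It has rank $m$ modulo each maximal ideal of $A$, and hence has a left inverse
$\eta$ over $A$. Let $W_k$ be the span of the columns of $\xi$.

Let $T$ be a column of $m$ variables, and put
$\mathscr K=\JJ^5+\JJ^{-1}\II_k^M$. By \eqref{eq:J} and the choice of $\xi$,
the coefficients of $f(\xi T)$ lie in $\mathscr K_P$ for every $P\in S$. Let
$\GG\subset\OO$ be the coherent ideal consisting of the functions $g$ such that
the entries of $g\eta$ lie in $\OO$ and the coefficients of $gf(\xi T)$ lie in
$\mathscr K$. Then $\GG$ is the unit ideal at every point of $S$. Hence
$\II_{k+1}=\II_k+\GG$ satisfies (a).

Let $w$ be as in (b). The first inequality gives $w(\mathscr K)\ge5w(\JJ)$.
Since $w(\II_{k+1})<w(\II_k)$, we have $w(\GG)=w(\II_{k+1})$, and so
$(\ell+1)w(\GG)<w(\JJ)$. Let $\zeta$ be a matrix whose columns are a basis of
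$W_k\cap\OO_w^N$. Then $\zeta=\xi(\eta\zeta)$. The entries of $\eta\zeta$ have
value at least $-w(\GG)$, and the coefficients of $f(\xi T)$ have value at
least $w(\mathscr K)-w(\GG)$. As $f$ has degree $\ell$, we get
$$w(f|W_k)\ge w(\mathscr K)-(\ell+1)w(\GG)\ge4w(\JJ).$$
This proves (b).
\end{proof}

We call subspaces $W'$ and $W''$ {\it orthogonal} if $f(x'+x'')=f(x')+f(x'')$
for all $x'\in W'$ and $x''\in W''$. Since $F$ is infinite, this is then an
identity of polynomials.

\begin{lemma}\label{lemma:glue}
Suppose that $\kappa$ is infinite. Let $c\ge1$, and let $W'$ and $W''$ be
orthogonal subspaces of dimension at least $c+n$. Then $W'+W''$ has a subspace
of dimension $c$ which is good at every $w\in\VV$ at which $W'$ or $W''$ is
good.
\end{lemma}

\begin{proof}
Choose a model with subbundles $\WW',\WW''$ and ideals $\CC',\CC''$ as in
(\ref{lemma:conductor}), with $e=4$. Let
$\mathscr A=\CC'\WW'\oplus\CC''\WW''$ and let $\psi:\mathscr A\to\OO^N$ be the
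sum map. By orthogonality, the coefficients of $f\circ\psi$ in local bases of
$\mathscr A$ lie in $\JJ^4$. Let $U\subset X$ be the open set where $\CC'$ or
$\CC''$ is the unit ideal. The valuations in question are those centered in
$U$, and we may assume that $U$ is not empty. On $U$ the map $\psi$ has rank at
least $c+n$.

Apply (\ref{lemma:general}) with a sufficiently ample line bundle. The images
of the resulting $c$ sections are independent on $U$, hence at the generic
point of $\XX$, where they span a subspace $W$ of $W'+W''$. If $w$ is centered
in $U$, trivialize the line bundle at its center. The images then form a basis
of $W\cap\OO_w^N$, and in this basis the coefficients of $f$ lie in
$\JJ^4\OO_w$.
\end{proof}

\begin{prop}\label{prop:global}
Suppose that $\kappa$ is infinite, and let $c\ge1$. Assume one of the
following.
\begin{enumerate}
\item[(i)] $\ell=2$, and $V=F^N$ has local index at least $2(c+n^2)$.
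\item[(ii)] $V=V_0\oplus\dots\oplus V_n$, where the $V_k$ are coordinate
subspaces of local index at least $c+n^2$.
\end{enumerate}
Then $V$ has a subspace of dimension $c$ which is good at every $w\in\VV$.
\end{prop}

\begin{proof}
Let $W_0,\dots,W_n$ be given by (\ref{prop:cover}), with $m=2(c+n^2)$ and
$V_k=V$ in case (i), and with $m=c+n^2$ in case (ii). We construct subspaces
$U_k\subset W_0+\dots+W_k$ of dimension $c+n(n-k)$, such that $U_k$ is good at
every $w\in\VV$ at which one of $W_0,\dots,W_k$ is good. Then $U_n$ is the
required subspace.

Let $U_0$ be any subspace of $W_0$ of dimension $c+n^2$. Given $U_{k-1}$, put
$W_k'=W_k\cap U_{k-1}^\perp$ in case (i), and $W_k'=W_k$ in case (ii). In both
cases $W_k'$ is orthogonal to $U_{k-1}$, has dimension at least $c+n^2$, and is
good wherever $W_k$ is good. Applying (\ref{lemma:glue}) to $U_{k-1}$ and
$W'_k$, we get $U_k$.
\end{proof}

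\section{Local-global principle - lifting}

We keep the notation of the last section. In this section we pass from good
subspaces to zeros of $f$, and prove the local-global principle.

\begin{prop}\label{prop:lift}
Suppose that $\kappa$ is infinite. Assume one of the following.
\begin{enumerate}
\item[(i)] $\ell=2$, and some subspace of dimension $2^n+n$ is good at every
$w\in\VV$.
\item[(ii)] There are $\ell^n$ subspaces of dimension $n+1$, supported on
pairwise disjoint sets of coordinates, each of which is good at every
$w\in\VV$.
\end{enumerate}
Then $f$ has a non-trivial zero over $F$.
\end{prop}

\begin{proof}
For each of the given subspaces, the ideal $\CC$ of (\ref{lemma:conductor}),
with $e=4$, is trivial along $X$ and hence trivial. So on a suitable model
$\XX$ these subspaces come from subbundles $\WW$ with $f(\WW)\subset\JJ^4$. By
(\ref{lemma:pencils}), we may assume that $\XX$ is finite over $(\PP^1_R)^n$.
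Put $\NN=\JJ^3$, and let $\OO(1)$ and $e_0$ be as in
(\ref{lemma:multiplication}). The line bundle $\OO(1)$ is ample. Fix an integer
$a$ such that $\ell a\ge e_0$ and each $\WW(a)$ is generated by global
sections.

We use (\ref{lemma:general}) to choose $\ell^n$ sections
$x_\alpha=(x_{\alpha1},\dots,x_{\alpha N})$ of $\OO(a)^N$. In case (i) they are
sections of $\WW(a)$ which are independent at each point of $X$. In case (ii)
we take one section of each $\WW(a)$, with no zero on $X$. In both cases the
matrix $(x_{\alpha i}^{\ell-1})$ has rank $\ell^n$ at each point of $X$, and
hence at each point of $\XX$. Let
$$\EE=\bigoplus_{i=1}^N(\ell a_i)^{-1}\NN .$$
By \eqref{eq:J}, $\EE\subset\JJ^2\OO^N$. The rank condition shows that the map
$$\lambda:\EE\to\NN((\ell-1)a)^{\oplus\ell^n},\qquad
\lambda_\alpha(y)=\sum_i\ell a_ix_{\alpha i}^{\ell-1}y_i,$$
is surjective. By Serre's vanishing theorem, we can choose a positive multiple
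$s$ of $\ell-1$ such that $\lambda$ induces a surjection
$$H^0(\XX,\EE(a+s))\to H^0(\XX,\NN(\ell a+s))^{\oplus\ell^n}.$$

Let $z_\alpha$ be the sections given by (\ref{lemma:multiplication}) for this
$s$ and $e=\ell a$. They have no common zero. The $x_\alpha$ are independent at
each point, so the section
$$x=\sum_\alpha z_\alpha x_\alpha\in H^0(\XX,\OO(a+s))^N$$
vanishes nowhere. Write $x=(x^{(1)},\dots,x^{(N)})$. We have
$(x^{(i)})^{\ell-1}=\sum_\alpha z_\alpha^{\ell-1}x_{\alpha i}^{\ell-1}$, in
case (i) because $\ell=2$, and in case (ii) because the supports are disjoint.
Hence the differential of $f$ at $x$ is
$$df_x(y)=\sum_\alpha z_\alpha^{\ell-1}\lambda_\alpha(y).$$
By the choice of $s$ and of the $z_\alpha$, it maps $H^0(\XX,\EE(a+s))$ onto
the finitely generated $R$-module
$$M=H^0(\XX,\NN(\ell a+\ell s)).$$
Choose $y_1,\dots,y_r\in H^0(\XX,\EE(a+s))$ such that the elements
$\mu_j=df_x(y_j)$ generate $M$.

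Expand $f(x+\sum T_jy_j)$ as a polynomial in $T_1,\dots,T_r$. The constant term
$f(x)$ is a section of $\JJ^4(\ell a+\ell s)$. Since $\JJ^4\subset\pi\NN$ and
$\XX$ is integral, it lies in $\pi M$. The linear term is $\sum T_j\mu_j$. By
\eqref{eq:J}, the coefficient of a monomial of degree $k\ge2$ is a section of
$\JJ^{2k-1}(\ell a+\ell s)$, and so it lies in $M$. We can therefore write
$$f\Big(x+\sum_jT_jy_j\Big)=\sum_j\big(\pi c_j+T_j+Q_j(T)\big)\mu_j,$$
where $c_j\in R$ and $Q_j\in R[T_1,\dots,T_r]$ has only terms of degree at
least $2$. Modulo $\mm$, the origin is a nonsingular solution of the $r$
equations $\pi c_j+T_j+Q_j(T)=0$. Since $R$ is henselian, they have a solution
$(t_1,\dots,t_r)$ in $R^r$. The section $x+\sum t_jy_j$ is a zero of $f$. It is
not the zero section, since it is congruent to $x$ modulo $\JJ$. Its value at
the generic point gives a non-trivial zero of $f$ in $F^N$.
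\end{proof}

From now on we write
$$m_n=2^{n+1}+2n(n+1).$$

\begin{theorem}\label{theorem:lgp}
Let $F$ have relative dimension $n$ over $R$, with $\ch(F)\ne2$. Let $q$ be a
nondegenerate quadratic form over $F$ whose Witt index over $F_v$ is at least
$m_n$ for every $v\in\Omega$. Then $q$ is isotropic.
\end{theorem}

\begin{proof}
The hypothesis is preserved by algebraic extensions of $F$. By
(\ref{lemma:infinite}) and Springer's theorem on extensions of odd degree, we
may assume that $\kappa$ is infinite. Let $f$ be a diagonalization of $q$ and
let $c=2^n+n$. Then $m_n=2(c+n^2)$. By (\ref{prop:global}(i)), some subspace of
dimension $c$ is good at every $w\in\VV$. Now apply (\ref{prop:lift}(i)).
\end{proof}

\begin{cor}\label{cor:lgp}
Let $F$ be as in (\ref{theorem:lgp}). Then
$$u(F)\le\sup_{v\in\Omega}u(F_v)+2m_n-2,$$
and the map $W(F)\to\prod_{v\in\Omega}W(F_v)$ of Witt rings is injective on
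$I^{n+4}(F)$.
\end{cor}

\begin{proof}
Let $q$ be anisotropic over $F$. By (\ref{theorem:lgp}), there is a
$v\in\Omega$ such that the anisotropic part of $q$ over $F_v$ has dimension at
least $\dim(q)-(2m_n-2)$. This gives the first statement. If $q$ is hyperbolic
over every $F_v$, it gives $\dim(q)<2m_n\le2^{n+4}$. The second statement now
follows from the Arason-Pfister Hauptsatz.
\end{proof}

For a field $E$, let $u_\ell(E)$ be the supremum of the numbers of variables of
diagonal forms of degree $\ell$ over $E$ with no non-trivial zero. Thus
$u_2(E)=u(E)$ if $\ch(E)\ne2$. A field is called {\it $\ell$-special} if the
degree of each of its finite extensions is a power of $\ell$.

\begin{theorem}\label{theorem:diagonal}
Let $F$ have relative dimension $n$ over $R$, and let $\ell$ be a prime not
equal to $\ch(F)$. Suppose that $\kappa$ is infinite or that $F$ is
$\ell$-special. If $\nu$ is an integer with $u_\ell(F_v)<\nu$ for every
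$v\in\Omega$, then
$$u_\ell(F)<\ell^n(n+1)(n^2+n+1)\,\nu .$$
\end{theorem}

\begin{proof}
If $\kappa$ is finite, then $F'=F$ in (\ref{lemma:infinite}), and we replace
$R$ by $R'$. So we may assume that $\kappa$ is infinite. Let $f$ be a diagonal
form in $\ell^n(n+1)(n^2+n+1)\nu$ variables, with non-zero coefficients. Divide
the variables into blocks of $\nu$. Each block has a non-trivial zero over each
$F_v$, so the sum of $n^2+n+1$ blocks has local index at least $n^2+n+1$. By
(\ref{prop:global}(ii)) with $c=n+1$, any $(n+1)(n^2+n+1)$ blocks support a
subspace of dimension $n+1$ which is good at every $w\in\VV$. We get $\ell^n$
such subspaces with disjoint supports, and (\ref{prop:lift}(ii)) applies.
\end{proof}

\begin{remark}\label{remark:sharp}
For $n\ge1$, the number $m_n$ in (\ref{theorem:lgp}) cannot be replaced by
$2^{n-1}$. Let $R=\mathbb C[[t]]$, let $k$ be an algebraic closure of $K$, and
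put $\lambda=1+t$. Let $F$ be the function field over $k$ of the product of the
$n$ elliptic curves $y_i^2=x_i(x_i-1)(x_i-\lambda)$. Auel and Suresh
(\cite[3.3]{as}) prove that the symbol $(x_1)\cdots(x_n)$ is non-zero in
$H^n(F,\mu_2)$ whenever $\lambda$ has positive value for a non-dyadic discrete
valuation of a subfield of $k$. Here we can use the order of vanishing at
$t=-1$ on $\mathbb Q(t)$. So the Pfister form
$q=\langle\langle x_1,\dots,x_n\rangle\rangle$ is anisotropic.

We claim that $q$ is hyperbolic over $F_v$ for every $v\in\Omega$. If $v(t)>0$,
then either $x_1$ or $(x_1-\lambda)/(x_1-1)$ is a unit with residue $1$. In
both cases $x_1$ is a square in $F_v$. If $v(t)=0$, then $v$ is trivial on $k$.
When $v(x_i)\ne0$ for some $i$, the element $(x_i-1)(x_i-\lambda)$ is a square
in $F_v$, and hence so is $x_i$. When all the $x_i$ are units, $q$ is isotropic
over $F_v$ because $\kappa(v)$ is a $C_{n-1}$-field.
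\end{remark}

\section{Local bound - bad characteristic case}

Suppose that $R$ is complete, $\ch(F)=0$, $\ch(\kappa)=p>0$ and
$[\kappa:\kappa^p]=p^d$. In this section we bound $u_p(F_v)$ for those
$v\in\Omega$ with $v(p)>0$. Such a valuation need not be discrete, and $F_v$
may have extensions with defect. We therefore count lengths under the Frobenius
map on a noetherian local ring dominated by $v$.

\begin{lemma}\label{lemma:frobenius}
Let $A$ be a noetherian local domain of characteristic $0$ whose residue field
$k$ has characteristic $p$, with $[k:k^p]=p^e$. Let $v$ be a real valuation
dominating $A$, with $v(p)=1$. Let $D\ge p^{e+\dim(A)}$ be an integer and
$0<\epsilon<1/(D+1)$. Then for any non-zero $b_0,\dots,b_D\in A$ there are
$c_0,\dots,c_D\in A$, not all zero, such that
$$v\Big(\sum_ib_ic_i^p\Big)>\min_iv(b_ic_i^p)+\epsilon .$$
\end{lemma}

\begin{proof}
For $\gamma\in\mathbb R$, let $A_\gamma=\{c\in A: v(c)\ge\gamma\}$ and let
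$h(\gamma)$ be the length of $A/A_\gamma$. The function $h$ is non-decreasing,
zero for $\gamma\le0$ and positive for $\gamma>0$. Since
$A_\gamma\supset\mm_A^j$ for $j\ge\gamma/v(\mm_A)$, we have
$h(\gamma)=O(\gamma^{\dim(A)})$ as $\gamma\to\infty$.

Suppose that the conclusion is false. Put $\beta_i=v(b_i)$ and consider the map
$$\bigoplus_{i=0}^DA_{(\gamma-\beta_i)/p}\to A_\gamma/A_{\gamma+1},
\qquad (c_i)\mapsto\sum_ib_ic_i^p .$$
It is additive, since $v(p)=1$. The target is killed by $p$, so we may let
$c\in A$ act on it as multiplication by $c^p$. The map is then $A$-linear, and
the target has length $p^e(h(\gamma+1)-h(\gamma))$. By our assumption, the
kernel is contained in $\bigoplus_iA_{(\gamma+1-\epsilon-\beta_i)/p}$. Hence
$$\sum_{i=0}^D\left(h\Big(\frac{\gamma+1-\epsilon-\beta_i}p\Big)
-h\Big(\frac{\gamma-\beta_i}p\Big)\right)
\le p^e\big(h(\gamma+1)-h(\gamma)\big).$$
If $g$ is non-decreasing and vanishes near $-\infty$, and $\delta>0$, then the
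integral of $g(\gamma+\delta)-g(\gamma)$ over $\gamma\le\tau$ lies between
$\delta g(\tau)$ and $\delta g(\tau+\delta)$. Integrating our inequality, we
obtain, with $\beta=\max_i\beta_i$,
$$(D+1)(1-\epsilon)\,h\Big(\frac{\tau-\beta}p\Big)\le p^eh(\tau+1)
\qquad\text{for all }\tau .$$
Let $\rho=(D+1)(1-\epsilon)/p^e$. Then $\rho>D/p^e\ge p^{\dim(A)}$. Define
$\gamma_0=1$ and $\gamma_{j+1}=p\gamma_j+\beta+1$. We have $\gamma_j=O(p^j)$
and $h(\gamma_j)\ge\rho^j$. This contradicts the bound on the growth of $h$.
\end{proof}

In the next proof we use the norm attached to an anisotropic form, as in
Springer's theory (\cite{springer}), and Brauer's method of diagonalization
(\cite{brauer}).

\begin{prop}\label{prop:bad}
Let $v\in\Omega$ with $v(p)>0$, and put $D=p^{n+d+1}$. Suppose that $p=2$ or
that $F$ is $p$-special. Then every form of degree $p$ over $F_v$ in at least
$D+\binom{D+p-1}{p-1}$ variables has a non-trivial zero. In particular, if
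$p=2$, then $u(F_v)\le2^{n+d+2}$.
\end{prop}

\begin{proof}
Normalize $v$ by $v(p)=1$ and put $|c|=p^{-v(c)}$. We need two facts about
$F_v$. A polynomial of degree $p$ without a root is irreducible, and $r$ forms
of degrees between $1$ and $p-1$ in more than $r$ variables have a common
non-trivial zero. Both are clear if $p=2$. If $F$ is $p$-special, then so is
$F_v$ by Krasner's lemma, and the first fact follows. For the second, the
common zero locus in projective space carries a zero-cycle whose degree is the
product of the degrees of the forms (\cite[Ch.~13]{fulton}). So it has a closed
point of degree prime to $p$, which must be rational.

Let $g$ be a form of degree $p$ with no non-trivial zero on an $F_v$-vector
space $V$ of dimension at least $D+\binom{D+p-1}{p-1}$. For independent
$x,y\in V$, the polynomial $g(Tx+y)$ has degree $p$ and no root, so it is
irreducible. As $F_v$ is complete, its roots all have the same absolute value.
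Hence $|g(x+y)|\le\max(|g(x)|,|g(y)|)$, and $\|x\|=|g(x)|^{1/p}$ is an
ultrametric norm on $V$. Fix $0<\epsilon<1/(D+1)$, and $0<t<1$ with
$t^{pD}\ge|p|^\epsilon$. Every subspace $U$ of $V$ has a complement $U'$ such
that
$$\|x+x'\|\ge t\max(\|x\|,\|x'\|)\qquad\text{for }x\in U,\ x'\in U'.$$
Indeed, subspaces of $V$ are closed, so we can adjoin vectors to $U$ one at a
time, the norm of each being arbitrarily close to its distance from the
subspace already obtained.

We choose non-zero vectors $x_0,\dots,x_D$ inductively. Let $U$ be the span of
$x_0,\dots,x_{j-1}$, where $j\le D$, and let $U'$ be a complement as above. In
$g(x+\sum_{i<j}T_ix_i)$, the coefficients of the monomials in the $T_i$ of
degrees $1,\dots,p-1$ are $\binom{j+p-1}{p-1}-1$ forms in $x$, of degrees
between $1$ and $p-1$. Since $\dim(U')\ge\binom{j+p-1}{p-1}$, they have a
common zero $x_j\ne0$ in $U'$. Put $b_i=g(x_i)$. For all $c_i\in F_v$ we then
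have
$$g\Big(\sum_ic_ix_i\Big)=\sum_ib_ic_i^p,\qquad
\Big\|\sum_ic_ix_i\Big\|\ge t^D\max_i\|c_ix_i\| .$$
Therefore, if the $c_i$ are not all zero,
\begin{equation}\label{eq:independent}
v\Big(\sum_ib_ic_i^p\Big)\le\min_iv(b_ic_i^p)+\epsilon .
\end{equation}

The inequality \eqref{eq:independent} remains true if we replace the $b_i$ by
sufficiently close elements of $F$, or multiply them by a common non-zero
factor. So we may assume that they lie in the local ring $A$ of a model at the
center of $v$. Let $k$ be the residue field of $A$, with $[k:k^p]=p^e$, and let
$\pp$ be the center of $v$ in $R$. Since $p\in\pp$, Cohen's structure theorem
shows that $R/\pp$ is finite over a power series ring over $\kappa$ in
$\dim(R/\pp)$ variables. As $k$ is finitely generated over $\kappa(\pp)$, it
follows that
$$e=d+\dim(R/\pp)+\trdeg(k/\kappa(\pp)).$$
By \eqref{eq:dimension}, $e+\dim(A)\le n+d+1$. Thus \eqref{eq:independent}
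contradicts (\ref{lemma:frobenius}).
\end{proof}

\section{Local bound - good characteristic case}

In this section we treat the valuations whose residue characteristic is
different from the degree of the form. They occur for every $\kappa$, since
$\Omega$ contains valuations which are not centered at $\mm$ when $n \geq 1$.

\begin{lemma}\label{lemma:good}
Let $v\in\Omega$ have center $\pp$ in $R$ and rational rank $r$. Let $\ell$ be
a prime not equal to $\ch(\kappa(v))$.
\begin{enumerate}
\item[(i)] We have $u_\ell(F_v)\le\ell^ru_\ell(\kappa(v))$.
\item[(ii)] If $\pp=\mm$, then $\trdeg(\kappa(v)/\kappa)\le n+1-r$. If
$\pp\ne\mm$, then $\kappa(v)$ has relative dimension at most $n-r$ over
$R/\pp$.
\item[(iii)] If $F$ is $\ell$-special, then so is $\kappa(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Gamma_v/\ell\Gamma_v$ has at most $\ell^r$ elements. Hence a
diagonal form in more than $\ell^ru_\ell(\kappa(v))$ variables has a subform in
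more than $u_\ell(\kappa(v))$ variables which, after scaling the form and the
variables, has unit coefficients. The reduction of this subform has a
non-trivial zero. That zero is nonsingular, and so lifts to $F_v$. This proves
(i). Statement (ii) is \eqref{eq:abhyankar}.

A monic irreducible polynomial over $\kappa(v)$ lifts to an irreducible
polynomial over $F$ of the same degree. So if $F$ is $\ell$-special, the simple
finite extensions of $\kappa(v)$ have degree a power of $\ell$. In particular
$\kappa(v)$ is perfect, and all its finite extensions are simple. This proves
(iii).
\end{proof}

\section{$u$-invariant and period-index bounds}

In this section we combine the local bounds with the local-global principle, by
induction on the relative dimension. Recall that $u(E(t))\ge2u(E)$ for any
field $E$. Hence $2u^{(j)}(\kappa)\le u^{(j+1)}(\kappa)$. Since a form is
defined over a finitely generated subfield, $u(E)\le u^{(j)}(\kappa)$ for every
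extension $E/\kappa$ of transcendence degree at most $j$.

\begin{theorem}\label{theorem:u}
Let $R$ be a complete noetherian local domain of positive dimension with
residue field $\kappa$, and let $F$ have relative dimension $n$ over $R$.
\begin{enumerate}
\item[(i)] If $\ch(F)=0$ and $\ch(\kappa)=2$, then
$u(F)\le2^{n+2}[\kappa:\kappa^2]+2^{n+2}(n+8)$.
\item[(ii)] If $\ch(\kappa)\ne2$, then
$u(F)\le2u^{(n)}(\kappa)+2^{n+2}(n+8)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $B_j=2^{j+2}[\kappa:\kappa^2]$ in case (i), and $B_j=2u^{(j)}(\kappa)$ in
case (ii). Then $2B_j\le B_{j+1}$, and we may assume that $B_n$ is finite. Put
$$c_n=\sum_{j=0}^n\frac{2m_j-2}{2^j}
=4(n+1)+\sum_{j=0}^n\frac{4j(j+1)-2}{2^j}\le4(n+1)+28=4(n+8),$$
and $c_{-1}=0$. We prove that $u(F)\le B_n+2^nc_n$ by induction on $n\geq 0$,
for all $R$ with residue field $\kappa$. By (\ref{cor:lgp}), it is enough to
show that
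$$u(F_v)\le B_n+2^nc_{n-1}\qquad\text{for all }v\in\Omega .$$

Let $\pp$ be the center of $v$ in $R$, and let $r=r(v)\ge1$. If $2\in\pp$, we
are in case (i), and $u(F_v)\le B_n$ by (\ref{prop:bad}). If $2\notin\pp$ and
$\pp=\mm$, we are in case (ii), and (\ref{lemma:good}) gives
$u(F_v)\le2^ru^{(n+1-r)}(\kappa)\le B_n$. Finally suppose that $2\notin\pp$ and
$\pp\ne\mm$. Then $R/\pp$ is a complete local domain of positive dimension with
residue field $\kappa$, and in case (i) it has characteristic $0$. By
(\ref{lemma:good}), the relative dimension $n'$ of $\kappa(v)$ over $R/\pp$
satisfies $0\le n'\le n-r$. By the same lemma and the induction hypothesis,
$$u(F_v)\le2^r(B_{n'}+2^{n'}c_{n'})\le B_n+2^nc_{n-1}.$$
This completes the induction.
\end{proof}

\begin{cor}\label{cor:dvr}
Let $K$ be a complete discretely valued field whose residue field $\kappa$ has
characteristic not $2$. Then
$$2u^{(n)}(\kappa)\le u^{(n)}(K)\le2u^{(n)}(\kappa)+2^{n+2}(n+8).$$
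\end{cor}

\begin{proof}
The upper bound is (\ref{theorem:u}(ii)). Let $E$ be a finite extension of
$\kappa(t_1,\dots,t_n)$. Lifting successive minimal polynomials, we find a
finite extension $F$ of $K(t_1,\dots,t_n)$ with a discrete valuation, extending
the Gauss valuation, whose residue field is $E$. If $q$ is a lift of an
anisotropic form over $E$ and $\varpi$ is a parameter, then $q\perp\varpi q$ is
anisotropic over $F$. Hence $u(F)\ge2u(E)$.
\end{proof}

\begin{remark}\label{remark:lower}
Let $\kappa=\mathbb F_2(s_1,\dots,s_d)$. The form $x^2+xy+y^2$ is anisotropic
over $\mathbb F_2$, so $\kappa$ has an anisotropic form of dimension $2^{d+1}$.
If $K$ is a complete discretely valued field with residue field $\kappa$, the
argument above gives $u(K(t_1,\dots,t_n))\ge2^{n+2}[\kappa:\kappa^2]$.
\end{remark}

\begin{theorem}\label{theorem:brauer}
Let $R$ be a complete noetherian local domain of positive dimension with
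residue field $\kappa$, and let $F$ have relative dimension $n$ over $R$. Let
$\ell$ be a prime and $b$ an integer. Assume one of the following.
\begin{enumerate}
\item[(i)] $\ch(F)=0$, $\ch(\kappa)=\ell$ and $[\kappa:\kappa^\ell]\le b$.
\item[(ii)] $\ch(\kappa)\ne\ell$, and $u_\ell(E)\le b$ for every extension
$E/\kappa$ of transcendence degree at most $n$.
\end{enumerate}
Then there is an integer $M$, depending only on $\ell$, $b$ and $n$, such that
$\ind(\alpha)$ divides $\per(\alpha)^M$ for every $\alpha\in\Br(F)$ whose
period is a power of $\ell$.
\end{theorem}

\begin{proof}
We first show, by induction on $n$, that there is an $M$ depending only on
$\ell$, $b$ and $n$ such that $u_\ell(F)\le M$ whenever $F$ is $\ell$-special.
Let $v\in\Omega$ have center $\pp$. If $\ell\in\pp$, then $u_\ell(F_v)$ is
bounded by (\ref{prop:bad}). If $\ell\notin\pp$, then
$u_\ell(F_v)\le\ell^{n+1}u_\ell(\kappa(v))$ by (\ref{lemma:good}). When
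$\pp=\mm$ we have $u_\ell(\kappa(v))\le b$ by (ii). When $\pp\ne\mm$, the
field $\kappa(v)$ is $\ell$-special and of relative dimension less than $n$
over $R/\pp$, so the induction hypothesis applies to it. Thus the numbers
$u_\ell(F_v)$ are bounded in terms of $\ell$, $b$ and $n$, and
(\ref{theorem:diagonal}) gives $M$.

Now let $F$ be arbitrary and let $\alpha\in\Br(F)$ have period $\ell$. Let $F'$
be a maximal algebraic extension of $F$ of degree prime to $\ell$. It is
$\ell$-special, it contains the $\ell^{\rm th}$ roots of unity, and
$\ind(\alpha_{F'})=\ind(\alpha)$. By the Merkurjev-Suslin theorem,
$\alpha_{F'}$ is a sum of symbols $(g_1,h_1)+\dots+(g_t,h_t)$. Take $t$
minimal, so that no $g_i$ is an $\ell^{\rm th}$ power. Consider the diagonal
form of degree $\ell$ with the $t+1$ coefficients
$$g_1g_2\cdots g_t,\quad h_1g_2\cdots g_t,\quad h_2g_3\cdots g_t,
\quad\dots,\quad h_t .$$
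It is a subform of the norm form of the standard Kummer space of this product
of symbols. By a theorem of Matzri (\cite[\S3]{matzri}), a non-trivial zero of
that norm form allows one to write $\alpha_{F'}$ as a sum of $t-1$ symbols.
Hence $t+1\le u_\ell(F')\le M$, and $\ind(\alpha)$ divides $\ell^M$.

This applies to all finite extensions of $F$. If $\alpha$ has period $\ell^j$,
then $\ell^{j-1}\alpha$ is split by an extension of degree dividing $\ell^M$.
Over that extension the period of $\alpha$ divides $\ell^{j-1}$. The theorem
follows by induction on $j$.
\end{proof}

Condition (ii) holds, for example, when $\kappa$ is a $C_i$-field. In view of
(\ref{remark:lower}) and of Leep's theorem for $p$-adic fields, it is natural
to ask whether the error term in (\ref{theorem:u}) is needed.

\begin{question}
Let $K$ be a complete discretely valued field of characteristic $0$ with
arbitrary residue field $\kappa$, and let $n\ge2$. Is
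$u^{(n)}(K)\le2^{n+2}[\kappa:\kappa^2]$ when $\ch(\kappa)=2$? Is
$u^{(n)}(K)=2u^{(n)}(\kappa)$ when $\ch(\kappa)\ne2$?
\end{question}

\end{document}
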